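# Sharp thresholds for uniqueness in stable-like martingale problems

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the Stroock–Varadhan uniqueness theorem fails for jump processes. In every dimension and for every order $\alpha\in(0,2)$, there is a uniformly elliptic, uniformly continuous jump kernel that belongs to two different Feller processes. The threshold modulus of continuity is $|\log r|^{-1/2}$: a small multiple of it implies uniqueness and a large multiple does not. For measurable lower order perturbations of the stable kernel, the exact condition is square-Dini decay. Finally, the Cauchy-driven equation $dX=b(X)\,dt+dZ$ is weakly well posed for all bounded measurable $b$ if and only if the dimension is one.

## 1. Introduction

Fix $d\ge1$ and $0<\alpha<2$. Write $\Lambda=(-\Delta)^{1/2}$ and $\delta_yu(x)=u(x+y)+u(x-y)-2u(x)$. Normalize $\nu(dy)=c_{d,\alpha}|y|^{-d-\alpha}dy$ so that $\int\delta_yu\,\nu(dy)=-\Lambda^\alpha u$. A *kernel* is a bounded Borel function $a(x,y)$ that is even in $y$. It is *elliptic* if $\inf a>0$. Put
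$$L_au(x)=\int\delta_yu(x)\,a(x,y)\,\nu(dy),\qquad \omega_a(r)=\sup_{|x-x'|\le r,\ y}|a(x,y)-a(x',y)|.$$
A *solution* of the martingale problem for an operator $L$ is the law of a càdlàg process $X$ such that $\varphi(X_t)-\int_0^tL\varphi(X_s)\,ds$ is a martingale for all $\varphi\in C_c^\infty(\mathbb R^d)$. The problem is *well posed* if each initial law admits exactly one solution.

For elliptic diffusions, continuity of the coefficients gives well-posedness [SV]. Measurability does not when $d\ge3$, by work of Nadirashvili [N] and Safonov [Sa]. For jump processes, the following was known.

**Continuous kernels.** Uniqueness holds under Dini-type conditions (Bass [B], Bass–Tang [BT], Jin [J]). The $L^p$ theory was recently extended to Dini kernels by Ryu [R], and to square-Dini kernels, $\int_0^1\omega_a(r)^2dr/r<\infty$, by Dong–Jung–Kim [DJK]. Adapting an example of C. Liu, [DJK] also shows that $L^p$ estimates fail beyond this class. Jiang–Xu [JX] disproved integral Aleksandrov–Bakelman–Pucci estimates for measurable kernels. These counterexamples concern estimates and do not decide whether the process is unique.

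**Measurable lower order terms.** Komatsu [Ko] and, for general Feller generators, Kühn–Kunze [KK] allow measurable perturbations of lower order. For $-\Lambda^\alpha$, [KK] requires order $\beta<\alpha$. In particular, bounded measurable drifts are allowed when $\alpha>1$.

**Critical drift.** For $\alpha=1$, uniqueness is known for small drifts, going back to Tsuchiya [T]. It is also known for bounded continuous drifts, by Tanaka–Tsuchiya–Watanabe [TTW] for $d=1$ and Chaudru de Raynal–Menozzi–Priola [CMP] for all $d$.

We determine where uniqueness ends in each setting. Let
$$\kappa(a)=\limsup_{r\to0}\ \omega_a(r)\sqrt{\log(1/r)}.$$
Say that $a$ has property **(NU)** if there are two conservative Feller semigroups whose generators both extend $(L_a,C_c^\infty)$, and whose processes have different laws from every starting point. Both processes then solve the martingale problem.

**Theorem 1.** There are $c_0,C_0\in(0,\infty)$, depending only on $d$ and $\alpha$, such that:

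(a) If $a$ is elliptic and $\kappa(a)<c_0\inf a$, the martingale problem for $L_a$ is well posed.

(b) For every $\varepsilon>0$ there is a jointly continuous kernel $a$, radial in $y$, with $|a-1|\le\varepsilon$, $\kappa(a)\le C_0$ and property (NU). Moreover, for some $f\in C_c^\infty$, the equation $u-L_au=f$ has two continuous viscosity solutions vanishing at infinity.

To my knowledge, (b) is the first example of non-uniqueness for a uniformly elliptic operator $L_a$, even among measurable kernels. Part (a) goes beyond the range of the $L^p$ theory. Square-Dini continuity implies $\kappa(a)=0$, but so does the modulus $(\log\frac1r\,\log\log\frac1r)^{-1/2}$, which is not square-Dini. We do not determine the optimal constants $c_0,C_0$.

**Theorem 2.** Let $\theta:[0,\infty)\to[0,\frac12]$ be continuous, concave and nondecreasing, with $\theta(0)=0$. Consider the Borel kernels with $|a(x,y)-1|\le\theta(|y|)$.

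(a) If $\int_0^1\theta(r)^2dr/r<\infty$, the martingale problem is well posed for all of them.

(b) Otherwise one of them is jointly continuous and has property (NU).

**Theorem 3.** Let $A_b=-\Lambda+b\cdot\nabla$.

(a) If $d=1$, the martingale problem for $A_b$ is well posed for every bounded Borel $b$.

(b) If $d\ge2$, there is a bounded Borel $b$, smooth outside a closed Lebesgue null set $K$, for which the problem has two solutions from every starting point. Both spend zero time in $K$.

By [Ku], Theorem 3 is equivalently a statement about weak solutions of $dX=b(X)\,dt+dZ$, where $Z$ is the isotropic Cauchy process.

**Ideas used.** The counterexample in Section 3 is an explicit symbol for which two Riesz products are both invariant. Each scale is steered by a statistic of finer scales, an idea taken from the $g$-measures of Bramson–Kalikow [BK]. The statistic is a complex Riesz product of Salem–Zygmund type. Oscillations at successively smaller jump lengths also appear in [JX], and Cauchy–Schwarz over scales appears in [DJK]. Section 5 uses iterated homogenization, in the spirit of [N, Sa]. Section 6 uses the classical factorization method for Riemann–Hilbert problems.

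## 2. Standard facts

We write $\mathbb T=\mathbb R/2\pi\mathbb Z$ and $\langle f\rangle$ for the mean of a periodic function. The conjugation operator $H$ on $\mathbb T$ has multiplier $-i\operatorname{sgn}k$, so $\Lambda=\partial H$ there.

The following facts apply to $L=L_a$ with $a\geq0$, and to $L=A_b$ with $b$ bounded. For $\lambda>0$, the *$\lambda$-potential* of a solution is the measure
$$m(f)=\mathbb E\int_0^\infty e^{-\lambda t}f(X_t)\,dt.$$

**(F1)** If the initial law is $\mu$, then $m(\lambda u-Lu)=\mu(u)$ for $u\in C_b^\infty$. The potentials for $\lambda$ in any open interval determine the law of each $X_t$. If these laws are unique for every $\mu$, then solutions are unique [EK, Theorem 4.4.2 and Corollary 4.4.3].

**(F2)** Solutions exist if the coefficients are continuous in $x$. If a family of coefficients is uniformly bounded, its solutions with a fixed initial law are tight, and $\mathbb P(\sup_{s\le t}|X_s-X_0|>R)\to0$ uniformly as $R\to\infty$. See [EK, §§3.9, 4.5] and [Str].

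Suppose solutions for $L_k$ converge weakly to a law $\mathbb P$, and let $m_k,m$ be the $\lambda$-potentials for a fixed $\lambda$. Then $\mathbb P$ solves the problem for $L$ provided that, for each $\varphi\in C_c^\infty$,
$$\inf_{h\in C_b}\Big(m(|L\varphi-h|)+\limsup_k m_k(|L_k\varphi-h|)\Big)=0.\tag{2.1}$$
Indeed, one replaces $L_k\varphi$ by $h$ in the martingale identity and passes to the limit.

**(F3)** Suppose solutions exist for every initial law, and near each point the coefficients agree with those of a well-posed problem. Then the problem is well posed. Existence need not be assumed if such agreement holds on every ball [EK, Theorems 4.6.1–4.6.3].

## 3. Non-uniqueness for continuous kernels

### 3.1. The construction

Let $\epsilon_k\in(0,1]$, $k\ge k_0\ge1$, satisfy $\epsilon_k\to0$ and $\sum\epsilon_k^2=\infty$. Let $n(k)$ be the least $n$ with $\sum_{j=k+1}^n\epsilon_j^2\ge1$. This sum is then at most $2$, and $n(k)$ is nondecreasing. Write $\mathsf c_j(t)=\cos(10^jt)$ and define
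$$s_k(t)=\frac{\operatorname{Im}\prod_{j=k+1}^{n(k)}\big(1+i\epsilon_j\mathsf c_j(t)\big)}{\operatorname{Im}\prod_{j=k+1}^{n(k)}\big(1+i\epsilon_j^2/2\big)},\qquad g_k=-\epsilon_ks_k\mathsf c_k .$$
The upper product has modulus at most $\exp(\frac12\sum\epsilon_j^2)\le e$. The lower product has modulus at least $1$ and argument $\sum\arctan(\epsilon_j^2/2)\in[0.45,1]$. Hence $|s_k|\le9$.

Fix $\phi\in C_c^\infty((\frac12,\frac32))$ with $\phi=1$ on $[\frac89,\frac{10}9]$. Our operator is $-q(x,D)$, where
$$q(x,\xi)=|\xi|^\alpha\Big(1+\sum_{k\ge k_0}g_k(x_1)\,\phi(10^{-k}|\xi|)\Big).\tag{3.1}$$

To find its kernel, let $\psi$ be the radial Schwartz function with $\int e^{-i\xi\cdot y}\psi(y)\,dy=|\xi|^\alpha\phi(|\xi|)$, and set $\Psi(y)=-|y|^{d+\alpha}\psi(y)/(2c_{d,\alpha})$. Since $\int\psi=0$, the kernel $\Psi(10^ky)$ gives the Fourier multiplier $-|\xi|^\alpha\phi(10^{-k}|\xi|)$. Thus $-q(x,D)=L_a$ with
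$$a(x,y)=1+\sum_{k\ge k_0}g_k(x_1)\Psi(10^ky).\tag{3.2}$$
We have
$$|\Psi(y)|\le C\min(|y|^{1+\alpha},|y|^{-1}),\qquad\text{and hence}\qquad \sup_y\sum_k|\Psi(10^ky)|\le C.\tag{3.3}$$
So (3.2) converges uniformly, $a$ is jointly continuous, and $|a-1|\le C\sup_k\epsilon_k$.

**Proposition 4.** If $\sup_k\epsilon_k$ is small enough, depending only on $d$ and $\alpha$, then $a$ has property (NU).

### 3.2. Two approximations with explicit invariant densities

Fix $\sigma\in\{-1,1\}$ and $N\ge k_0$. Define $q_N$ and $a_N$ by (3.1) and (3.2) with the following changes: keep $s_k$ for $k\le N$, replace it by $\sigma$ for $N<k\le n(N)$, and replace it by $0$ for $k>n(N)$.

For either sign, $a_N\to a$ uniformly. We take $\sup\epsilon_k$ so small that all $a_N\ge\frac12$. Put
$$\rho_N=\prod_{j=k_0}^{n(N)}(1+\sigma\epsilon_j\mathsf c_j).$$
We regard functions on $\mathbb T$ as periodic functions of $x_1$.

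**Lemma 5.** $\langle\rho_N\,L_{a_N}u\rangle=0$ for all $u\in C^\infty(\mathbb T)$.

*Proof.* A relation $\sum l_j10^j=0$ with integers $|l_j|\le2$ forces all $l_j=0$. Therefore
$$\Big\langle\prod_jp_j(\mathsf c_j)\Big\rangle=\prod_j\langle p_j(\mathsf c_j)\rangle\quad\text{for polynomials $p_j$ of degree at most }2.\tag{3.4}$$

It suffices to take $u=e^{i\xi t}$ with $\xi\in\mathbb Z\setminus\{0\}$. Every nonzero frequency of $\rho_N$ lies within $10^k/9$ of $\pm10^k$ for some $k\in[k_0,n(N)]$. Suppose $|\xi|$ lies in none of the corresponding windows $(\frac1210^k,\frac3210^k)$. Then $L_{a_N}u=-|\xi|^\alpha u$ and $\langle\rho_Nu\rangle=0$, as required.

Now suppose $|\xi|$ lies in the $k$th window, and put $\phi_0=\phi(10^{-k}|\xi|)$. Write $\rho_N=P\,(1+\sigma\epsilon_k\mathsf c_k)\,Q$, where $P$ contains the factors with $j<k$ and $Q$ those with $j>k$. By (3.4),
$$\langle Q\rangle=1,\qquad\langle s_kQ\rangle=\sigma.$$
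For $k>N$ the second identity holds because $s_k$ was replaced by $\sigma$. For $k\le N$ it follows from $n(k)\le n(N)$ and
$$\langle(1+i\epsilon_j\mathsf c_j)(1+\sigma\epsilon_j\mathsf c_j)\rangle=1+i\sigma\epsilon_j^2/2.$$

We must compute the mean of
$$e^{i\xi t}P\,(1+\sigma\epsilon_k\mathsf c_k)\,(Q-\phi_0\epsilon_k\mathsf c_k\,s_kQ).$$
The frequencies of $Q$ and $s_kQ$ are multiples of $10^{k+1}$. The other factors together have degree less than $4\cdot10^k$. We may therefore replace $Q$ and $s_kQ$ by their means, which gives
$$\Big\langle e^{i\xi t}P\,\big(1+\sigma\epsilon_k(1-\phi_0)\mathsf c_k-\phi_0\epsilon_k^2\mathsf c_k^2\big)\Big\rangle .$$
The frequencies of $P$ and $P\mathsf c_k^2$ lie within $10^k/9$ of $0$ or $\pm2\cdot10^k$, so they miss the window. The frequencies of $P\mathsf c_k$ lie where $\phi_0=1$. The mean is therefore zero. ∎

### 3.3. Proof of Proposition 4

The operator $B_N=L_{a_N}+\Lambda^\alpha$ is a finite sum of Schwartz convolutions, each multiplied by a trigonometric polynomial. It is bounded on the space $C_\infty$ of continuous functions vanishing at infinity, and it maps bounded functions into $C_b^\infty$. By bounded perturbation and the positive maximum principle, $L_{a_N}$ generates a Feller semigroup $T^N$. It is conservative because the coefficients are bounded and there is no killing.

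*Step 1: long-time averages.* Let $u\in C^\infty(\mathbb T)$. At a maximum point $x$,
$$-L_{a_N}u(x)\ge\int(u(x)-u(x+y))\,\nu(dy)\ge c\,(u(x)-\langle u\rangle),$$
since the density of $\nu$ is bounded below on $[-\pi,\pi]^d$. Together with the same estimate at a minimum, this gives (compare [JX])
$$\operatorname{osc}u\le C\operatorname{osc}L_{a_N}u,\tag{3.5}$$
with $C$ independent of $N$.

The map $L_{a_N}:W^{\alpha,2}(\mathbb T)\to L^2(\mathbb T)$ is a smoothing perturbation of $-\Lambda^\alpha$. It is thus Fredholm of index zero, and solutions with smooth data are smooth. By (3.5), its kernel consists of the constants. By Lemma 5, its range is the orthogonal complement of $\rho_N$.

Let $f_0=\mathsf c_{k_0}$. By (3.4), $\langle\rho_N\rangle=1$ and $\langle f_0\rho_N\rangle=\sigma\epsilon_{k_0}/2$. So $L_{a_N}u=f_0-\sigma\epsilon_{k_0}/2$ has a smooth periodic solution. Dynkin's formula and (3.5) give
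$$\Big|\int_0^tT^N_sf_0(x)\,ds-\frac{\sigma\epsilon_{k_0}}2\,t\Big|\le C\qquad\text{for all }x,\ t,\ N.\tag{3.6}$$

*Step 2: the limit semigroup.* For $f\in C_c^\infty$, let $u_N=(1-L_{a_N})^{-1}f$. Then
$$u_N=(1+\Lambda^\alpha)^{-1}(f+B_Nu_N)\in C_b^\infty,\qquad\|u_N\|_\infty\le\|f\|_\infty.$$
The estimate of Caffarelli–Silvestre [CS, Theorem 12.1] bounds a Hölder norm of $u_N$ by $C(\|u_N\|_\infty+\|L_{a_N}u_N\|_\infty)$. Its exponent and constant depend only on $d$, $\alpha$ and the upper and lower bounds of the kernel. So the $u_N$ are equicontinuous. By (F2), they vanish at infinity uniformly in $N$.

A diagonal argument now gives a subsequence along which $(1-L_{a_N})^{-1}$ converges strongly on $C_\infty$ to an operator $G^\sigma$. Since $a_N\to a$ uniformly,
$$G^\sigma(1-L_a)\varphi=\varphi\qquad(\varphi\in C_c^\infty).$$
Thus $G^\sigma$ has dense range. By the Trotter–Kato theorem [EN, Theorem III.4.9], the $T^N$ converge strongly to a Feller semigroup $T^\sigma$ whose resolvent at $1$ is $G^\sigma$. The last display shows that its generator extends $(L_a,C_c^\infty)$.

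By the tail bound in (F2), the transition probabilities converge weakly. Hence $T^\sigma$ is conservative and satisfies (3.6). Letting $t\to\infty$ in (3.6) distinguishes $\sigma=1$ from $\sigma=-1$ at every starting point. ∎

### 3.4. Proofs of Theorems 1(b) and 2(b)

For Theorem 1(b), take $\epsilon_k=k^{-1/2}$ with $k_0$ large. Then $n(k)\le5k$, so $g_k$ has degree at most $2\cdot10^{5k}$. Bernstein's inequality gives
$$|g_k(t)-g_k(t')|\le18k^{-1/2}\min(1,10^{5k}r)\qquad\text{for }|t-t'|\le r<1.$$
If $10^{5k}\le r^{-1/2}$, this is at most $18\sqrt r$. Otherwise $k\ge\frac1{10}\log_{10}(1/r)$. By (3.3), $\kappa(a)\le C_0$ with $C_0$ independent of $k_0$.

Since $T^+\ne T^-$, we have $G^+f\ne G^-f$ for some $f\in C_c^\infty$. Each of these functions is a uniform limit of classical solutions of $u-L_{a_N}u=f$, and $a_N\to a$ uniformly. By the usual stability argument at touching points, both are viscosity solutions of $u-L_au=f$.

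For Theorem 2(b), take $k_0=1$ and $\epsilon_k=c\,\theta(10^{-k})$, so that $\sum\epsilon_k^2=\infty$. Concavity gives
$$\theta(10^{-k})\le\theta(|y|)\max(1,|10^ky|^{-1}).$$
By the first bound in (3.3), $|a(x,y)-1|\le Cc\,\theta(|y|)$. Choose $c$ small. ∎

## 4. Uniqueness up to the threshold

### 4.1. Tools

Let $p=2+d/\alpha$, with conjugate exponent $p'$. Put $\|u\|_{\alpha,p}=\|u\|_p+\|\Lambda^\alpha u\|_p$. This is equivalent to the Bessel potential norm and dominates $\|u\|_\infty$. In this section, $u$ is smooth with all derivatives in $L^p$, and constants $C$ depend only on $d$ and $\alpha$. The *spectrum* of a function is the support of its Fourier transform.

We use two published inequalities.

First, let $\Pi$ be a symmetric Lévy measure and let $g$ be bounded and even. By [BB, Theorem 1], the multiplier
$$\frac{\int(1-\cos\xi\cdot y)\,g(y)\,\Pi(dy)}{\int(1-\cos\xi\cdot y)\,\Pi(dy)}$$
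has norm at most $(p-1)\|g\|_\infty$ on $L^p$. Consequently, for $x$-independent kernels $g$ and $a_0\ge1$, and $U_\lambda=(\lambda-L_{a_0})^{-1}$,
$$\|L_gu\|_p\le C\|g\|_\infty\|\Lambda^\alpha u\|_p,\qquad\lambda\|U_\lambda f\|_p+\|\Lambda^\alpha U_\lambda f\|_p\le C\|f\|_p.\tag{4.1}$$
For the second bound, take $\Pi=a_0\nu$ and $g=1/a_0$, and note that $\lambda U_\lambda$ is convolution with a probability measure.

Second, since $p\geq2$, Stein's square function inequality [St] gives
$$\Big\|\Big(\int|\delta_yu|^2\,|y|^{-d-2\alpha}dy\Big)^{1/2}\Big\|_p\le C\|u\|_{\alpha,p}.\tag{4.2}$$

Suppose $a=a_0+g$ with $a_0$ independent of $x$. By (F1), the $\lambda$-potential of any solution satisfies
$$m(f)=\mu(U_\lambda f)+m(L_gU_\lambda f)\qquad\text{for Schwartz }f.\tag{4.3}$$

### 4.2. Proof of Theorem 2(a)

Take $a_0=1$ and put $V_\theta u=\int|\delta_yu|\,\theta(|y|)\,\nu(dy)$, so that $|L_gu|\le V_\theta u$. Split the integral at $|y|=r$. Cauchy–Schwarz, (4.1) and (4.2) give, for $\lambda\geq 1$,
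$$\|V_\theta U_\lambda f\|_p\le C\Big[\Big(\int_0^r\theta(s)^2\frac{ds}s\Big)^{1/2}+\frac1{\lambda r^{\alpha}}\Big]\|f\|_p\le\tfrac12\|f\|_p,$$
where we first choose $r$ small and then $\lambda$ large.

Let $\eta\ge0$ be an even mollifier. Then $|L_g(\eta*u)|\le\eta*V_\theta u$. Applying (4.3) to $\eta*f$ and using $m\ge0$, we obtain
$$\|\eta*m\|_{p'}\le C+\tfrac12\|\eta*m\|_{p'}.$$
The left side is finite, so $\|m\|_{p'}\le2C$. The difference $m$ of two potentials with the same $\mu$ then satisfies $\|m\|_{p'}\le\frac12\|m\|_{p'}$ by (4.3). It vanishes, and (F1) gives uniqueness.

For existence, mollify $a$ in $x$. The resulting kernels $a_k$ obey the same bound, so their potentials are bounded in $L^{p'}$. Also $L_{a_k}\varphi\to L_a\varphi$ in $L^p$ by dominated convergence. Any weak limit of the solutions therefore satisfies (2.1), with $h=L_{a_j}\varphi$ and $j$ large. ∎

### 4.3. Proof of Theorem 1(a)

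Put $Vu=\int|\delta_yu|\,\nu(dy)$.

**Lemma 6.** (i) If $u$ has spectrum in $\{|\xi|\le R\}$ with $R\ge2$, then $\|Vu\|_p\le C\sqrt{\log R}\,\|u\|_{\alpha,p}$.

(ii) For every kernel $g$ and every $r>0$,
$$\|L_gu\|_p\le C\|g\|_\infty\big(\|\Lambda^\alpha u\|_p+r^{-\alpha}\|u\|_p\big)+\omega_g(r)\|Vu\|_p.$$

*Proof.* (i) The region $|y|>1$ contributes at most $C\|u\|_p$. On $1/R\le|y|\le1$, use Cauchy–Schwarz and (4.2). On $|y|<1/R$, use
$$\|\delta_yu\|_p\le|y|^2\|\nabla^2u\|_p\le C|y|^2R^{2-\alpha}\|u\|_{\alpha,p}.$$

(ii) By scaling, assume $r=1$. Tile $\mathbb R^d$ by cubes $Q$ of diameter $1$, with centers $x_Q$. Replacing $g(x,y)$ by $g(x_Q,y)$ for $x\in Q$ costs at most $\omega_g(1)Vu$. The region $|y|>1$ then contributes at most $C\|g\|_\infty\|u\|_p$.

Let $\chi_Q$ be translates of one smooth cutoff, with $\chi_Q=1$ within distance $1$ of $Q$. On $Q$, the remaining term equals $L_{g_Q}(\chi_Qu)$, where $g_Q(y)=g(x_Q,y)1_{|y|\le1}$. Now apply (4.1) and
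$$\sum_Q\|\chi_Qu\|_{\alpha,p}^p\le C\|u\|_{\alpha,p}^p.$$
This last inequality is elementary for orders $0$ and $2$, and follows for order $\alpha$ by complex interpolation. ∎

*Step 1: localization.* By a constant time change, assume $\inf a=1$. Solutions exist by (F2). Fix $x_0$, and replace $a(x,y)$ by $a(\pi x,y)$, where $\pi$ is the nearest-point projection onto a small closed ball around $x_0$. By (F3), it suffices to prove uniqueness when $a=a_0(y)+g(x,y)$ with
$$a_0\ge1,\qquad\|g\|_\infty\le c_0,\qquad\omega_g(r)\le\frac{c_0}{\sqrt{\log(2+1/r)}}\quad\text{for all }r>0.\tag{4.4}$$
Fix $\lambda\ge1$.

*Step 2: doubly exponential frequency blocks.* Let $R_n=4^{2^n}$ for $n\ge-1$, so that $4R_n\le R_{n+1}$ for $n\ge0$. Let $\Phi\in C_c^\infty(\{|\xi|<2\})$ be radial and equal to $1$ on the unit ball. Put $S_n=\Phi(D/R_n)$ for $n\ge0$, and $S_{-1}=0$. Let $g_n=S_ng$, with $S_n$ acting in $x$. From (4.4) and the rapid decay of $\check\Phi$,
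$$\|g_n\|_\infty\le Cc_0,\qquad\omega_{g_n}\le C\omega_g,\qquad\|g-g_n\|_\infty\le Cc_02^{-n/2}.$$

For a finite signed measure $m$, put $M_n=\|S_nm\|_{p'}<\infty$. If $h\in L^p\cap C_b$ has spectrum in $\{|\xi|\le R_n\}$, then $h=S_nh$, and so
$$|m(h)|\le M_n\|h\|_p.\tag{4.5}$$

Let $f$ be a Schwartz function with $\|f\|_p\le1$, and put $u_l=U_\lambda(S_l-S_{l-1})f$ for $l\geq0$. Its spectrum lies in $\{|\xi|\le2R_l\}$, and for $l\ge1$ also in $\{|\xi|\ge R_{l-1}\}$. By (4.1) and Lemma 6(i),
$$\|u_l\|_{\alpha,p}\le C,\qquad\|u_l\|_p\le CR_{l-1}^{-\alpha},\qquad\|Vu_l\|_p\le C2^{l/2}.$$

Define $h_{l,l}=L_{g_l}u_l$, and $h_{i,l}=L_{g_i-g_{i-1}}u_l$ for $i>l$. Then $L_gu_l=\sum_{i\ge l}h_{i,l}$, with uniform convergence because $Vu_l$ is bounded. We have
$$\|h_{i,l}\|_p\le Cc_02^{(l-i)/2}\qquad(i\ge l).$$
For $i=l$, this is Lemma 6(ii) with $r=1/R_{l-1}$. For $i>l$, use $|h_{i,l}|\le\|g_i-g_{i-1}\|_\infty Vu_l$. The spectrum of $h_{i,l}$ lies in $\{|\xi|\le4R_i\}$, so (4.5) gives
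$$|m(h_{i,l})|\le Cc_02^{(l-i)/2}M_{i+1}.\tag{4.6}$$

*Step 3: an a priori bound from positivity.* Let $m\ge0$ be the potential of a solution. Put $\mathcal M_n=\max_{k\le n}2^{-k/4}M_k$. We show that $\mathcal M_n$ is bounded.

Choose an integrable $\Gamma\ge0$, with spectrum in the unit ball, that majorizes the absolute value of the convolution kernel of $\Phi(D/4)$. A large multiple of $\Gamma_*\!*(1+|\cdot|)^{-d-1}$ will do, where $\Gamma_*\ge0$ is a nonzero Schwartz function with spectrum in the unit ball. Put $\Gamma_n=R_n^d\Gamma(R_n\cdot)$. Every $v\in C_b$ with spectrum in $\{|\xi|\le4R_n\}$ satisfies $|v|\le\Gamma_n*|v|$.

For $l\le n$, apply this to $h_{n,l}$ and to each $\delta_yu_l$. We get
$$|h_{n,l}|+|L_{g-g_n}u_l|\le\Gamma_n*\big(|h_{n,l}|+\|g-g_n\|_\infty Vu_l\big).$$
The right side has spectrum in $\{|\xi|\le R_n\}$ and $L^p$ norm at most $Cc_02^{(l-n)/2}$. Since $m\ge0$, (4.5) and (4.6) yield
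$$|m(L_gu_l)|\le Cc_0\Big(\sum_{i=l}^{n-1}2^{(l-i)/2}M_{i+1}+2^{(l-n)/2}M_n\Big)\le Cc_02^{l/4}\mathcal M_n .$$
By (4.3),
$$m(S_kf)=\mu(U_\lambda S_kf)+\sum_{l=0}^km(L_gu_l).\tag{4.7}$$
Taking the supremum over $f$ gives $M_k\le C+Cc_02^{k/4}\mathcal M_n$ for $k\le n$. Thus $\mathcal M_n\le C+Cc_0\mathcal M_n$. For $c_0$ small, $\sup_n\mathcal M_n<\infty$.

*Step 4: uniqueness.* Let $m$ be the difference of two potentials with the same initial law. By Step 3, $\mathcal M=\sup_k2^{-k/4}M_k$ is finite. Summing (4.6) over all $i\ge l$ gives
$$|m(L_gu_l)|\le Cc_02^{l/4}\mathcal M.$$
Identity (4.7) now holds without the $\mu$ term, so $\mathcal M\le Cc_0\mathcal M$. For $c_0$ small, $m=0$. Since $\lambda\ge1$ was arbitrary, (F1) completes the proof. ∎

## 5. Critical drift: non-uniqueness for $d\ge2$

All drifts in this section are periodic functions of $(x_1,x_2)$ with values in $\mathbb R^2\times\{0\}$. On functions of $(x_1,x_2)$, the operator $\Lambda$ acts as in dimension two. The computations therefore take place on $\mathbb T^2$.

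For smooth $b$ on a torus, $A_b$ is an elliptic pseudodifferential operator of order one, with principal symbol $-|\xi|+ib\cdot\xi$. The homotopy $A_{tb}$ shows that it has index zero, and solutions with smooth data are smooth. By the maximum principle, its kernel consists of the constants, and $G_b=(1-A_b)^{-1}$ exists and is a positive contraction for the supremum norm. By (F1), $G_bf(x)$ is the $1$-potential of $f$ for the process started at $x$.

### 5.1. Homogenization

Below, $\langle\cdot\rangle_z$ is the mean over $z\in\mathbb T$.

**Lemma 7.** Let $e\in\{e_1,e_2\}$. Let the vector field $B$ and the functions $F,\rho$ be smooth in $(x,z)\in\mathbb T^2\times\mathbb T$, with
$$\langle\rho\rangle_z=1,\qquad\Lambda_z\rho+\partial_z\big((B\cdot e)\rho\big)=0.\tag{5.1}$$
Put $\bar B=\langle B\rho\rangle_z$ and $B^N(x)=B(x,Nx\cdot e)$, and define $\bar F,F^N$ likewise. Then $G_{B^N}F^N\to G_{\bar B}\bar F$ uniformly as the integer $N$ tends to infinity.

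*Proof.* Let $u=G_{\bar B}\bar F$ and $\mathcal A_x=-\Lambda_z+(B\cdot e)\partial_z$. The map $(v,c)\mapsto\mathcal A_xv+c$ sends $\{v\in W^{s+1,2}(\mathbb T):\langle v\rangle=0\}\times\mathbb C$ to $W^{s,2}(\mathbb T)$ and has index zero. Pairing with $\rho$ shows that it is injective. So it is an isomorphism for each $s\geq0$, and it depends smoothly on $x$. Hence there is a smooth $v(x,z)$ with
$$-\mathcal A_xv=(B-\bar B)\cdot\nabla u+F-\bar F,$$
because the right side is orthogonal to $\rho$ in $z$.

Set $u_N(x)=u(x)+N^{-1}v(x,Nx\cdot e)$. Expand $v$ in a Fourier series and use $\big||k+Nle|-N|l|\big|\le|k|$. This gives
$$\Lambda u_N=\Lambda u+(\Lambda_zv)(x,Nx\cdot e)+O(1/N)$$
uniformly. It follows that $(1-A_{B^N})u_N=F^N+O(1/N)$. Apply the contraction $G_{B^N}$. ∎

### 5.2. The building block

The block turns a drift of size at most $|t|/2$ across a shear flow into an effective drift $t$ along it.

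Choose $\chi,\zeta\in C^\infty(\mathbb T;[0,1])$ such that $\chi=1$ on an open arc $I$, $\zeta=1$ on $\operatorname{supp}\chi$, and $\langle\zeta\rangle\le\frac13$. Choose a nonzero $h\in C_c^\infty(I)$ with $\langle h\rangle=0$, $|h|\le\frac14$ and $|Hh|\le\frac12$.

The function $Hh$ is not constant on any arc outside $\operatorname{supp}\chi$. Otherwise the holomorphic function with boundary values $h+iHh$ would be constant on an arc, and hence constant. So there is a smooth $w$, supported outside $\operatorname{supp}\chi$, with $\langle w\rangle=0$ and $\langle w\,Hh\rangle=1$.

For $|t|\le1$, put
$$\rho(t,z)=1+t\,Hh(z),\qquad\beta(t,z)=\frac{t\,h(z)}{\rho(t,z)}.$$
Since $\Lambda Hh=-h'$ and $\frac12\le\rho\le\frac32$,
$$\Lambda_z\rho+\partial_z(\beta\rho)=0,\quad\langle\beta\rho\rangle_z=0,\quad\langle w\rho\rangle_z=t,\quad\langle\zeta\rho\rangle_z\le\tfrac12,\quad|\beta|\le\tfrac12|t|.\tag{5.2}$$

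### 5.3. Iteration

Let $\mathbf e_n=e_1$ for even $n$ and $\mathbf e_n=e_2$ for odd $n$. Put $z_n=N_n\,x\cdot\mathbf e_n$, with integers $N_n$ to be chosen. For $\tau\in\{0,1\}$, start from $\chi_0=\zeta_0=1$, $b_0=0$ and $t_0^\tau=\tau$. Define
$$\chi_n=\chi_{n-1}\chi(z_n),\qquad\zeta_n=\zeta_{n-1}\zeta(z_n),\qquad t_n^\tau=\beta(t_{n-1}^\tau,z_n),$$
$$b_n=b_{n-1}+\chi_{n-1}w(z_n)\mathbf e_{n-1},$$
and put $b_n^\tau=b_n+t_n^\tau\mathbf e_n$ for $n\geq0$. By induction, $|t_n^\tau|\le2^{-n}$ and
$$t_n^\tau(x)\ne0\ \Rightarrow\ \chi_n(x)=1,\qquad\qquad\chi_n(x)\ne0\ \Rightarrow\ b_n(x)=0.\tag{5.3}$$

We have $b_n^\tau=B^{N_n}$ in the notation of Lemma 7, with $e=\mathbf e_n$ and
$$B(x,z)=b_{n-1}(x)+\chi_{n-1}(x)w(z)\mathbf e_{n-1}+\beta(t^\tau_{n-1}(x),z)\mathbf e_n.$$
The density $\rho(t_{n-1}^\tau(x),z)$ satisfies (5.1). Where $t^\tau_{n-1}\ne0$, this follows from (5.2), because $b_{n-1}=0$ there by (5.3). Elsewhere, $\rho=1$ and $B\cdot\mathbf e_n$ does not depend on $z$. By (5.2) and (5.3),
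$$\bar B=b_{n-1}+\chi_{n-1}t^\tau_{n-1}\mathbf e_{n-1}=b_{n-1}^\tau.$$
Also, $F=\zeta_{n-1}(x)\zeta(z)$ satisfies $0\le\bar F\le\frac12\zeta_{n-1}$.

Write $G_n^\tau=G_{b_n^\tau}$. By Lemma 7, we can choose $N_n$ successively so large that, for both values of $\tau$,
$$\|G_n^\tau f-G_{n-1}^\tau f\|_\infty\le\tfrac1{10}4^{-n}\quad\text{for }f\in\{e^{ix_1},\zeta_0,\dots,\zeta_{n-1}\},\tag{5.4}$$
$$\|G_n^\tau\zeta_n\|_\infty\le\tfrac12\|G_{n-1}^\tau\zeta_{n-1}\|_\infty+4^{-n}.$$
By periodic averaging, we can also arrange $\langle\zeta_n\rangle\le2^{-n}$. The two displayed inequalities imply
$$\|G_k^\tau\zeta_n\|_\infty\le3\cdot2^{-n}\qquad(k\ge n).\tag{5.5}$$

### 5.4. Proof of Theorem 3(b)

Define
$$b=\sum_{n\ge1}\chi_{n-1}w(z_n)\mathbf e_{n-1}.$$
Since $w\chi=0$, at most one term is nonzero at each point. So $|b|\le\|w\|_\infty$.

Let $K_n=\{x:z_j\in\operatorname{supp}\chi\text{ for all }j\le n\}$. This set is closed, and $1_{K_n}\le\zeta_n$. Outside $K_n$, we have $b=b_n=b_k^\tau$ for all $k\ge n$. Hence $b$ is smooth outside the closed null set $K=\bigcap_nK_n$, and
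$$|b-b_n|+|b_k^\tau-b_n|\le C\zeta_n\qquad(k\ge n).\tag{5.6}$$

Fix a starting point $x$. Let $\mathbb P^\tau$ be a weak limit point, as $k\to\infty$, of the solutions with drift $b_k^\tau$. Let $m^\tau$ be its $1$-potential. By (5.5), $m^\tau(\zeta_n)\le3\cdot2^{-n}$, so $m^\tau(K)=0$. By (5.5) and (5.6), condition (2.1) holds with the continuous approximants $A_{b_n}\varphi$. Thus $\mathbb P^0$ and $\mathbb P^1$ both solve the martingale problem for $A_b$.

Finally, let $f=e^{ix_1}$. By (5.4), $m^\tau(f)$ lies within $1/30$ of
$$G_0^\tau f(x)=\frac{e^{ix_1}}{2-i\tau}.$$
These two numbers are at distance $1/(2\sqrt5)>2/30$. Hence $\mathbb P^0\ne\mathbb P^1$. ∎

## 6. Critical drift: well-posedness for $d=1$

We prove Theorem 3(a). Let $\mathcal H^s$ be the Hardy space of the disc. We use the following classical facts [G].

- *F. and M. Riesz.* If $m$ and $Hm$ are finite measures, then $m+iHm\in\mathcal H^1$.
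- *M. Riesz.* $H$ is bounded on $L^s(\mathbb T)$ for $1<s<\infty$.
- *Helson–Szegő.* If $\Theta$ is real and $\|\Theta\|_\infty<\pi/2$, then $H$ is bounded on $L^2(e^{H\Theta}dx)$.
- *Sector estimate.* If $f$ is holomorphic and nonvanishing, $|\arg f|\le\gamma$ and $s\gamma<\pi/2$, then $\|f\|_{\mathcal H^s}^s\le|f(0)|^s/\cos(s\gamma)$. This holds because $|f|^s\cos(s\gamma)\le\operatorname{Re}f^s$.

By (F3) and scaling, we may assume that $b$ is $2\pi$-periodic. Let $|b|\le M$ with $M\ge1$. Put $\gamma=\arctan M$, and fix $s\in(1,\pi/(2\gamma))$.

*Step 1: integrability and existence.* Project the $\lambda$-potential $m$ and the initial law $\mu$ of a solution to $\mathbb T$. By (F1), the distribution $F=Hm+bm$ satisfies
$$F'=\mu-\lambda m.$$
Its mean has modulus at most $M/\lambda$. So $F$ is a function with $\|F\|_\infty\le C(M,\lambda)$. In particular $Hm$ is a measure, and $W=m+iHm\in\mathcal H^1$.

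On the boundary, $|\operatorname{Im}W|\le M(\operatorname{Re}W+\|F\|_\infty)$. By the Poisson formula, this also holds in the disc. The sector estimate applied to $W+\|F\|_\infty$ gives $W\in\mathcal H^s$ and
$$\|m\|_{L^s(\mathbb T)}\le C(M,\lambda).$$
This bound holds uniformly for the mollifications $b_k$ of $b$, and $b_k\to b$ in $L^{s'}(\mathbb T)$. Existence follows from (F2).

*Step 2: factorization.* Put $\Theta=\arctan b$ and $v=e^{-H\Theta}$. Let $E=\exp(i(\Theta+iH\Theta))$, extended holomorphically to the disc. Its boundary values are $ve^{i\Theta}$, and $|\arg E|\le\gamma$. So $E$ and $E^{-1}$ belong to $\mathcal H^s$. On the boundary, the product $Y=EW$ satisfies
$$\operatorname{Im}Y=v\,(m\sin\Theta+Hm\cos\Theta)=vF\cos\Theta\in L^s.\tag{6.1}$$

We claim that $Y\in\mathcal H^s$. Since $m$ is positive, $\operatorname{Re}W>0$ in the disc, and so $|\arg Y|\le\frac\pi2+\gamma<\pi$. The principal square root $J=\sqrt Y$ therefore satisfies $\operatorname{Re}J\ge c|J|$. By Cauchy–Schwarz, $J\in\mathcal H^s$. Moreover,
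$$2c\,|\operatorname{Im}J|^2\le2\operatorname{Re}J\,|\operatorname{Im}J|=|\operatorname{Im}Y|.$$
Thus $\operatorname{Im}J\in L^{2s}$. By M. Riesz's theorem, $J\in\mathcal H^{2s}$, which proves the claim.

*Step 3: uniqueness.* Take two solutions with the same initial law, and let $m,F,W,Y$ now denote the differences of the corresponding objects. Then $Y=EW\in\mathcal H^s$, identity (6.1) holds, and $F'=-\lambda m\in L^1$.

Since $\langle m\rangle=0$, we have $Y(0)=0$. Hence $\operatorname{Re}Y=-H(\operatorname{Im}Y)$ and $\langle vF\cos\Theta\rangle=0$. The continuous function $F$ must therefore vanish somewhere, so $\|F\|_\infty\le C\lambda\|m\|_1$. Cauchy–Schwarz and the Helson–Szegő theorem give
$$\|m\|_1\le\langle|Y|v^{-1}\rangle\le C\|Y\|_{L^2(v^{-1})}\le C\|vF\|_{L^2(v^{-1})}\le C\|F\|_\infty\le C\lambda\|m\|_1,$$
with constants depending only on $b$. Thus $m=0$ for all small $\lambda$. By uniqueness of Laplace transforms and right-continuity, the two laws of $X_t$ agree modulo $2\pi$.

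For each positive integer $\ell$, the same argument applies to $X_{\ell t}/\ell$, whose drift $b(\ell\,\cdot)$ is again $2\pi$-periodic. So the two characteristic functions of $X_t$ agree at all rational points, and hence everywhere. By (F1), the solutions coincide. ∎
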